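\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}
\title{Optimal $L^p$ discrepancy for convex bodies with isolated flat points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L^p$ norm, over translations, of the lattice point discrepancy of a convex body dilated by $R$, whose boundary has finitely many flat points of order at most $\gamma$. For $d\ge7$ we prove the optimal bound $R^{(d-1)(1-1/\gamma)}+R^{d-2-(d-1)/p}$. It holds for all $1\le p\le\infty$ if $\gamma>10/3$. For arbitrary $\gamma$ it holds when $p$ exceeds an explicit threshold, equal to $2+6/(d-5)$ for $d\ge18$. We determine how the first term decreases when the normals at the flat points are Diophantine. For rational normals we isolate a main term with optimal remainder. A weaker estimate improves the known one in every dimension.
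\end{abstract}
\maketitle

\section{Introduction}

Given a convex body $B\subset\R^d$, a dilation $R\ge1$ and a translation $z\in\R^d$, consider the discrepancy
\[
D_R(z)=\sum_{m\in\Z^d}\chi_{RB}(z+m)-R^d|B|.
\]
This is a function on $\T^d$ with mean zero and Fourier coefficients $R^d\widehat\chi_B(Rm)$, $m\ne0$. We write $\|\cdot\|_p$ for the norm of $L^p(\T^d)$. For a smooth boundary with positive Gaussian curvature, Brandolini, Colzani, Gigante and Travaglini \cite{BCGT} showed that
\begin{equation}\label{old1}
\|D_R\|_p\le\begin{cases}
cR^{\frac{d-1}2}& p<2d/(d-1),\\
cR^{\frac{d(d-1)}{d+1}(1-\frac1p)}& p>2d/(d-1).
\end{cases}
\end{equation}
Together with Gariboldi \cite[Theorem 4]{BCGGT}, they then allowed finitely many flat points of order at most $\gamma$. The bounds \eqref{old1} persist for $\gamma\le2$, while for $2<\gamma\le d+1$
\begin{equation}\label{old2}
\|D_R\|_p\le\begin{cases}
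cR^{(d-1)(1-\frac1\gamma)}& p\le 2d/(d+1-\gamma),\\
cR^{\frac{d(d-1)}{d+1}(1-\frac2{\gamma p})}& p>2d/(d+1-\gamma).
\end{cases}
\end{equation}
For $\gamma>d+1$ the first line holds for all $p$. That line is attained by a flat point with rational normal.

For finite $p$ and fixed $R$, these are the estimates recorded in the recent survey \cite{Sc}. More is known after averaging over dilations \cite{CGG} or rotations \cite{Ga}. For $p=\infty$, positive curvature and $d\ge4$, Guo \cite{Gu}, refining M\"uller \cite{Mu}, obtained the exponent $d-2+\frac{d^2+3d+8}{d^3+d^2+5d+4}$. The exponent $d-2$ was reached for ellipsoids by Bentkus and G\"otze \cite{BG} ($d\ge9$) and G\"otze \cite{Go} ($d\ge5$), and for elliptic paraboloids by Chamizo and Pastor \cite{CP}. Planar flat points with Diophantine normals are treated in \cite{MN} and \cite[Theorem 9]{BCGGT}.

The proofs of \eqref{old1} and \eqref{old2} use only the size of $\widehat\chi_B$. Here we also use its oscillation, and we find the correct exponent for large $p$.

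Several ingredients are borrowed. The dyadic rescaling at a flat point is that of \cite{BCGGT}. Quadratic exponential sums are controlled by successive minima as in \cite{Go}. The moments of these minima are estimated by a system of inequalities of the kind introduced by Eskin, Margulis and Mozes \cite{EMM} and made sharp in \cite{BGHM}. We run this argument along the degenerate Hessian of an arbitrary support function. We then combine it with a large values inequality in the manner of Hal\'asz and Montgomery \cite{Mo}, differencing in a nondegenerate direction as in \cite{Mu}.

We write $e(t)=e^{2\pi it}$. The symbols $\lesssim$ and $\approx$ denote inequalities up to constants, and $\avg$ denotes a mean value.

\section{Statements of the results}

The first definition comes from \cite{BCGGT}.

\begin{definition}
Let $\gamma>1$. A point of $\partial B$ is an isolated flat point of order $\gamma$ if, in Cartesian coordinates $(x,t)\in\R^{d-1}\times\R$ centered there, $\partial B$ is locally a graph $t=\Phi(x)$ with the following properties for $x\ne0$: $\Phi$ is smooth, the eigenvalues of $\Phi''(x)$ are $\gtrsim|x|^{\gamma-2}$, and $|\partial^\alpha\Phi(x)|\le c_\alpha|x|^{\gamma-|\alpha|}$ for every $\alpha$.
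\end{definition}

\begin{definition}
Let $0<\tau\le d-1$. A unit vector $\Theta$ is of type $\tau$ if
\[
\inf_{0\neq m\in\Z^d}|m|\dist(m,\R\Theta)^\tau>0 .
\]
Every unit vector is of type $0$. For $0\le\tau\le d-1$, let $\mathcal B(\gamma,\tau)$ be the class of convex bodies whose boundary is smooth with positive Gaussian curvature outside a finite, possibly empty, set of isolated flat points, of order at most $\gamma$ and with normals of type $\tau$.
\end{definition}

Thus $\mathcal B(\gamma,0)$ is the class considered in \eqref{old2}. Put
\[
\beta=\frac{(\gamma-1)(d-1-\tau)}{\gamma+\tau},\qquad
p_d=\begin{cases}
15/2& d=7,\\
9/2& 8\le d\le10,\\[2pt]
\frac{2(d-2)(d-3)(d+6)}{(d-6)(d-4)(d+2)}-1& 11\le d\le17,\\[4pt]
2+\frac6{d-5}& d\ge18.
\end{cases}
\]
For $\tau=0$ we have $\beta=(d-1)(1-1/\gamma)$. Our main result is the following.

\begin{theorem}\label{main}
Let $d\ge7$, $B\in\mathcal B(\gamma,\tau)$ and $p_d<p\le\infty$. Then, for every $R\ge1$,
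\[
\|D_R\|_p\le c\left(R^{\beta}+R^{d-2-\frac{d-1}p}\right).
\]
\end{theorem}

Almost every direction is of type $\tau$ for all $\tau<d-1$, so the first term can be dropped for almost every rotation of $B$. With no assumption on the normals, we obtain the whole range of $p$ unless $\gamma$ is small.

\begin{corollary}\label{cor}
Let $d\ge7$ and $\gamma>10/3$, or let $d\ge18$ and $\gamma>2+\frac{2(d+1)}{d^2-4d+1}$. If $B\in\mathcal B(\gamma,0)$ and $1\le p\le\infty$, then
\[
\|D_R\|_p\le\begin{cases}
cR^{(d-1)(1-\frac1\gamma)}& 1/p\ge 1/\gamma-1/(d-1),\\
cR^{d-2-\frac{d-1}p}& 1/p<1/\gamma-1/(d-1).
\end{cases}
\]
\end{corollary}

This covers $C^\infty$ boundaries whose curvature vanishes at a flat point, since the order of such a point is at least $4$. None of the above exponents can be lowered.

\begin{theorem}\label{sharp}
Let $d\ge2$ and $1\le p\le\infty$.

1) There is a smooth convex body with positive Gaussian curvature such that $\|D_R\|_p\ge cR^{d-2-(d-1)/p}$ for all large odd integers $R$.

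2) Let $\gamma>2$ and let $B\in\mathcal B(\gamma,0)$ have exactly one flat point, with $\Phi(x)=|x|^\gamma$ and normal $\Theta$. Suppose that $\tau=0$ and $\Theta$ is rational, or that $0<\tau\le d-1$ and $|m|\dist(m,\R\Theta)^\tau$ is bounded on an infinite subset of $\Z^d$. Then $\limsup_{R\to\infty}R^{-\beta}\|D_R\|_p>0$.
\end{theorem}

The rational case of 2) is contained in \cite[Theorem 5]{BCGGT}. The next result holds in all dimensions. Already for $\tau=0$ it improves the second line of \eqref{old2} for every finite $p$.

\begin{theorem}\label{alld}
Let $d\ge2$, $B\in\mathcal B(\gamma,\tau)$ and $2d/(d-1)<p\le\infty$. Then
\[
\|D_R\|_p\le c\left(R^{\beta}+R^{\frac{d(d-1)}{d+1}(1-\frac1p)}\right).
\]
\end{theorem}

For rational normals, the effect of the flat points is carried by one-dimensional Fourier series, whose leading terms are computed for model flat points in \cite{BCGGT}.

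\begin{theorem}\label{rational}
Let $d\ge7$, $p_d<p\le\infty$ and $B\in\mathcal B(\gamma,0)$. Assume that the normals at the flat points are rational, and let $\mathcal N$ be the set of nonzero integer vectors parallel to one of them. Then
\[
\Big\|D_R(z)-\sum_{m\in\mathcal N}R^d\widehat\chi_B(Rm)e(m\cdot z)\Big\|_p\le cR^{d-2-\frac{d-1}p}.
\]
\end{theorem}

One expects $\|D_R\|_p\lesssim R^\beta+R^{(d-1)/2+\eps}+R^{d-2-(d-1)/p+\eps}$ for all $d,p,\gamma,\tau$. We do not prove this in full. For $d=2$ it contains the Gauss circle conjecture. For $d\ge7$ our results leave open only the interval $2d/(d-1)<p<p_d$, and only when $\beta<d-2-(d-1)/p_d$.

\section{Estimates for the exponential sums}

Let $h$ be real, smooth and homogeneous of degree one in the cone generated by a ball $\{|\xi-\xi_0|\le c_0\}$, with $|\xi_0|\approx1$. Assume that in this ball $h''(\xi)v\cdot v\gtrsim|v|^2$ for $v\perp\xi$, and that $c_0$ is small in terms of the other constants. We call such a phase admissible. If $h'''v$ denotes the derivative of $h''$ along $v$, homogeneity gives
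\begin{equation}\label{euler}
h''(\xi)\xi=0,\qquad h'''(\xi)\xi=-h''(\xi),\qquad (h'''(\xi)v)\xi=-h''(\xi)v.
\end{equation}
Let $R,N\ge1$ and $\vartheta\in\R^d$. Let $I_*$ be the cube with center $N\xi_0$ and side $c_0N/(10d)$, and let $W$ be smooth, with $W(\cdot/N)$ supported in the concentric cube of half the side. We study
\begin{equation}\label{KS}
K(z)=\sum_{m\in\vartheta+\Z^d}W(m/N)e(Rh(m)+m\cdot z),\qquad
S=R^{\frac{3-d}2}N^{-\frac{d+1}2}K .
\end{equation}
The moduli of these functions are periodic. Constants may depend on the constants above and on bounds for the derivatives of $h$ and $W$, but not on $R,N,\vartheta$. In the rest of this section $d\ge7$, and
\[
P=N^2/R,\qquad a=R/N,\qquad a_*=\min(1,a),\qquad A(m)=Rh''(m).
\]

For $m\in I_*$ and $Q>0$ consider the symplectic lattice
\[
\Lambda(m,Q)=\left\{\left(Q^{-1}v,\;Q(y-A(m)v)\right):(v,y)\in\Z^{2d}\right\}.
\]
Let $\lambda_1\le\dots\le\lambda_{2d}$ be its successive minima, and put $\alpha_k=(\lambda_1\cdots\lambda_k)^{-1}$, $\alpha_0=1$, $\alpha=\alpha_d$. We use the following classical facts; see \cite[Chapter VIII]{Ca} and \cite{BGHM}. The lattice is isometric to its dual, so $\lambda_i\lambda_{2d+1-i}\approx1$. Hence $\alpha_k\lesssim\alpha$ and $\alpha_{d+1}\approx\alpha_{d-1}$. The unit ball about the origin contains $\approx\alpha$ lattice points, and any unit ball contains $\lesssim\alpha$. The lattice points in the span of the first $k$ minimal vectors form a lattice of covolume $\approx1/\alpha_k$.

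From now on a cube is a dyadic subcube of $I_*$. If $I$ has center $m_I$ and side $L$, put
\[
Q_I=(P/L)^{1/2},\qquad\Lambda(I)=\Lambda(m_I,Q_I),\qquad\mu(I)=Q_I^{2-d}\alpha(I),
\]
where $\alpha(I)$ refers to $\Lambda(I)$. We have $\|A(m)-A(m')\|\lesssim|m-m'|/P$. Therefore, if $|m-m_I|\lesssim L$ and $Q\approx Q_I$, the natural map $\Lambda(I)\to\Lambda(m,Q)$ changes lengths by bounded factors. In particular $\mu$ is comparable on adjacent cubes of the same size.

A subgroup $\Gamma\subset\Z^{2d}$ is isotropic if $y\cdot v'=y'\cdot v$ for all $(v,y),(v',y')\in\Gamma$. We write $|\Gamma|_I$ for the covolume of its image in $\Lambda(I)$.

\begin{lemma}\label{subspace}
Let $2/(d-2)<b\le1$, $\theta=(d-2)b/2-1$ and $\theta'=\max(\theta/2,\theta-b/2)$. Let $\Gamma$ be isotropic of rank $k\ge1$, let $I$ have side $L$, and let $J$ run over its subcubes of side $\eps L$. Then
\[
\avg_J|\Gamma|_J^{-b}\lesssim|\Gamma|_I^{-b}\begin{cases}\eps^{-\theta}&k=d,\\ \eps^{-\theta'}&k<d.\end{cases}
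\]
\end{lemma}

\begin{proof}
Let $x\mapsto(Vx,V'x)$ be an isometry from $\R^k$ onto the span of the image of $\Gamma$ in $\Lambda(I)$. Let $s_1\le\dots\le s_k$ be the singular values of
\[
M(m)=V'-Q_I^2(A(m)-A(m_I))V .
\]
Passing to $\Lambda(m,\eps^{-1/2}Q_I)$ sends $(Vx,V'x)$ to $(\eps^{1/2}Vx,\eps^{-1/2}M(m)x)$. Since $|Vx|+|M(m)x|\approx|x|$, for $m\in J$ we have
\begin{equation}\label{cov}
|\Gamma|_J\approx|\Gamma|_I\,\eps^{k/2}\prod_{i=1}^k\left(1+s_i(m)/\eps\right).
\end{equation}
Write $m=m_I+Lu$.

Let $k\le2$, and fix a unit vector $x$. If $|Vx|$ is small, then $s_k\gtrsim1$ on $I$. Otherwise \eqref{euler} gives $\|h'''(\xi_0)Vx\|\gtrsim1$. The differential of $M(m)x$ in $u$ is $-h'''(m/N)Vx$. As $c_0$ is small, a fixed partial derivative of a fixed component of $M(m)x$ stays away from zero. In both cases $\{s_k\le\delta\}$ occupies a fraction $O(\delta)$ of $I$. By \eqref{cov}, the average of $(|\Gamma|_I/|\Gamma|_J)^b$ is $O(\log(2/\eps))$, which suffices.

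Let $k\ge3$. We need two facts.

a) \emph{On each ray from the origin, the set $\{m\in I:s_2(m)\le\delta\}$ has length $O(\delta L)$.} We may take $\delta$ small. At each point $m$ of this set there is a unit vector $x$ with $|M(m)x|\le\delta$ and $Vx\perp m$, and then $|Vx|\approx1$. For two such pairs $(m,x)$ and $(m',x')$, isotropy gives
\[
Q_I^2\left|(A(m)-A(m'))Vx\cdot Vx'\right|\le2\delta .
\]
By homogeneity, $Q_I^2(A(m)-A(m'))$ is $h''(m/N)$ times a scalar of modulus $\approx|m-m'|/L$. If $|x-x'|$ is below a small constant, positivity of $h''$ yields $|m-m'|\lesssim\delta L$. A finite covering of the unit sphere proves a).

b) \emph{There is a function $f$, constant on rays, with $s_k\ge f$ on $I$ and such that $f^{-b}$ has bounded mean on the doubled cube $2I$.} Fix a small $c>0$. If $s_k\ge c$ on $I$, take $f=c$. Otherwise $\|M(m_1)\|<c$ for some $m_1\in I$, and all singular values of $V$ are $\approx1$. Since $A(m)m=0$,
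\[
M(m)^*m=M(m_1)^*m+Q_I^2V^*A(m_1)m
\]
is linear in $m$. Take $f=|M(m)^*m|/|m|$. As a function of $u$, the vector $N^{-1}M(m)^*m$ is affine, with linear part $V^*h''(m_1/N)+O(c)$. This has at least $k-1\ge2$ singular values $\gtrsim1$. Since $b\le1$, b) follows.

The product in \eqref{cov} is at least $\eps^{-1}f\,(1+s_2/\eps)^{k-2}$. Every ray meeting $I$ meets $2I$ in length $\gtrsim L$, so polar coordinates give
\[
\avg_J\left(|\Gamma|_I/|\Gamma|_J\right)^b\lesssim\eps^{-(k-2)b/2}\int_0^1(1+r/\eps)^{-(k-2)b}\,dr .
\]
This is $O(1)$ if $(k-2)b\le1$, and $O(\eps^{1-(k-2)b/2})$ otherwise.
\end{proof}

\begin{lemma}\label{moment}
With $b,I,J$ as above, $\avg_J\mu(J)^b\lesssim\eps\,\mu(I)^b$.
\end{lemma}

\begin{proof}
We must show that $\avg_J\alpha(J)^b\lesssim\eps^{-\theta}\alpha(I)^b$. Fix $\theta'<\theta''<\theta$ and a small dyadic number $\eps_0$. It suffices to treat $\eps=\eps_0^n$. The children of a cube will be its subcubes of relative side $\eps_0$. The map from the lattice of a cube to that of a child, and its inverse, have norm at most $C_0=C_0(\eps_0)$, and we may take $C_0$ large. Let $\mathcal A_k(n)\lesssim C_0^{dn}$ be the least constant such that
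\[
\avg_J\alpha_k(J)^b\le\mathcal A_k(n)\,\alpha(I)^b\qquad(\eps=\eps_0^n)
\]
for all $I,R,N$ and all phases with the given bounds.

Say that a cube has a gap at $k\le d$ if $\lambda_{k+1}>C_0^3\lambda_k$. Let $\Gamma_k\subset\Z^{2d}$ correspond to the lattice points in the span of the first $k$ minimal vectors. If there is a gap, the symplectic products of these vectors are integers of modulus at most $\lambda_k^2\le C_0^{-3}\lambda_d\lambda_{d+1}<1$. So $\Gamma_k$ is isotropic. Moreover every child has the same $\Gamma_k$, because $\lambda_{k+1}/C_0>C_0\lambda_k$. If there is no gap, then $\alpha_k^2\le C_0^3\alpha_{k-1}\alpha_{k+1}$.

Apply Lemma \ref{subspace} to the cubes with a gap, and the Cauchy--Schwarz inequality to the others. If $\eps_0$ is small enough we get, for $1\le k<d$ and with $C=C(\eps_0)$,
\begin{equation}\label{rec1}
\mathcal A_k(n+1)\le\eps_0^{-\theta''}\mathcal A_k(n)+C\left(\mathcal A_{k-1}(n)\mathcal A_{k+1}(n)\right)^{1/2}.
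\end{equation}

For $k=d$ we cannot afford a constant at each step. Given a chain of children $I=I_0\supset\dots\supset I_n$, let $j\le n$ be the least index such that $I_j,\dots,I_{n-1}$ all have a gap at $d$. Then $I_n$ and $I_j$ have the same $\Gamma_d$. By Lemma \ref{subspace}, the chains with this value of $j$ contribute $\lesssim\eps_0^{-(n-j)\theta}\alpha(I_j)^b$ to the mean of $\alpha(I_n)^b$ over a given $I_j$. If $j>0$, then $I_{j-1}$ has no gap, so $\alpha(I_j)\le C\alpha_{d-1}(I_{j-1})$. Hence
\begin{equation}\label{rec2}
\mathcal A_d(n)\le C\eps_0^{-n\theta}\Big(1+\sum_{i<n}\eps_0^{i\theta}\mathcal A_{d-1}(i)\Big).
\end{equation}

Let $g_k$ be the maximum of $\theta''$ and $\limsup_n\log\mathcal A_k(n)/\log\eps_0^{-n}$. Then $g_0=\theta''$, and $2g_k\le g_{k-1}+g_{k+1}$ by \eqref{rec1}. Thus $g_{d-1}\le\theta''/d+(1-1/d)g_d$. By \eqref{rec2}, $g_d\le\max(\theta,g_{d-1})$. These two inequalities force $g_d\le\theta$ and $g_{d-1}<\theta$. So the sum in \eqref{rec2} is bounded.
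\end{proof}

\begin{lemma}\label{global}
Let $L_0=Pa_*^{2(d-1)/(d-2)}$ and $2/(d-2)<b\le1/2$. If $I$ runs over all cubes of side $L\lesssim L_0$, then
\[
\avg_I\mu(I)^b\lesssim\frac LP\,a_*^{(d-2)b-2}.
\]
\end{lemma}

\begin{proof}
Note that $L_0\le N$, and put $Q=(P/L_0)^{1/2}\ge1/a_*$. By Lemma \ref{moment}, it suffices to show that $\alpha(\Lambda(m,Q))^{1/2}$ has bounded mean on $I_*$. So we count the $(v,y)\in\Z^{2d}$ with $|v|\le Q$ and $|y-A(m)v|\le1/Q$. If $a\ge1$, then $Q=1$ and their number is bounded.

Let $a<1$, so that $(aQ)^{d-1}=Q$, and put $\omega=m/|m|$. Then $|y|\lesssim aQ$ and $|y\cdot\omega|\le1/Q$. Two vectors $v$ with the same $y$ differ by some $v'$ with $|v'|\le2Q$ and $\dist(v',\R\omega)\lesssim1/(aQ)$. The numbers of such $y$ and such $v'$ have means over $\omega$ bounded by constant multiples of
\[
1+\sum_{0<|y|\lesssim aQ}(Q|y|)^{-1}\lesssim1,\qquad 1+\sum_{0<|v'|\le2Q}(aQ|v'|)^{1-d}\lesssim1 .
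\]
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

Fix a smooth $w\ge0$, supported in $[-3/5,3/5]^d$, whose integer translates sum to $1$. For a cube $I$ of side $L$, let $K_I$ be the sum $K$ with the extra weight $w((m-m_I)/L)$. Then $K=\sum_IK_I$, the sum being over all cubes of side $L$. For a family $\F$ of such cubes put $K_\F=\sum_{I\in\F}K_I$.

\begin{lemma}\label{local}
Let $P\ge1$ and let $I$ have side $L\gtrsim P^{1/3}$. Then $\|K_I\|_\infty\lesssim L^{d-1}\mu(I)^{1/2}$. If also $L\lesssim P^{1/2}a_*^{1/4}$, then $\|K_I\|_4^4\lesssim L^{3d-5}P\mu(I)$.
\end{lemma}

\begin{proof}
Let first $L\approx P^{1/3}$, so that $Q_I\approx L$. We may replace $Rh$ by its quadratic Taylor polynomial at $m_I$, absorbing the remainder into the weight, which stays smooth at scale $L$. Expanding the square and applying Poisson summation for each difference $v$ gives
\[
|K_I|^2\lesssim L^d\sum_{|v|\lesssim L}\sum_{y\in\Z^d}\left(1+L|y-A(m_I)v|\right)^{-2d-1}\lesssim L^d\alpha(I)\approx L^{2d-2}\mu(I).
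\]
This holds for any weight smooth at scale $L$ with the same support. For larger $L$, split $K_I$ along the cubes of side $\approx P^{1/3}$ contained in $I$ and its neighbors, and apply Lemma \ref{moment} with $b=1/2$. This is where $d\ge7$ is needed.

The integral of $|K_I|^4$ is a sum over quadruples $n\pm(u+v)/2$, $n\pm(u-v)/2$. Here $n\in\vartheta+\frac12\Z^d$, $u\in\Z^d$, and $v$ runs over a coset of $2\Z^d$ determined by $n$ and $u$. In the Taylor expansion at $n$ the odd terms cancel, and the phase is $A(n)u\cdot v$ plus a remainder of fourth order. The remainder is absorbed into the weight, because $RN^{-3}L^4\lesssim1$. Poisson summation in $v$ bounds the sum over $u,v$ by $L^d\alpha(\Lambda(n,L))\approx L^{2d-2}\mu(J)$, where $J\ni n$ is a cube of side $\approx P/L^2\gtrsim1$. Sum over $n$ and apply Lemma \ref{moment} with $b=1$ and $\eps\approx P/L^3$.
\end{proof}

\begin{lemma}\label{large}
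Let $P\ge1$ and let $\F$ be a family of cubes of side $L\gtrsim P^{1/2}$, with total volume $\lesssim\mathcal V$. If $T>0$, $H\ge1$ and $TH\lesssim L$, then for every measurable $E\subset\T^d$
\[
\int_E|K_\F|\lesssim\Big(\frac{\mathcal V|E|}T\Big)^{1/2}+\mathcal V|E|\left[\Big(\frac{TH}P\Big)^{d/2}+\frac1T\Big(\frac P{HL^2}\Big)^{d/2}\right]^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $u\perp\xi_0$ be a unit vector, and let $A'$ be the restriction of $h''(\xi_0)$ to $\xi_0^\perp$. By \eqref{euler}, on $\xi_0^\perp\oplus\R\xi_0$ we have
\[
h'''(\xi_0)(\xi_0+\delta u)=-\begin{pmatrix}A'+O(\delta)&\delta A'u/|\xi_0|\\ \delta(A'u)^*/|\xi_0|&0\end{pmatrix}.
\]
For small $\delta$ the determinant has modulus $\approx\delta^2$. By rational approximation there is $v_0\in\Z^d$ with $|v_0|\lesssim1$ and $|\det h'''(\xi_0)v_0|\gtrsim1$, with constants independent of $c_0$.

For bounded $T$ the lemma follows from Parseval's identity. Otherwise, changing $T$ and $H$ by bounded factors, we may assume that they are integers and that $TH|v_0|\le L$. Put $v=Hv_0$. Let $f(m)$ be the coefficients of $K_\F$, regard $E$ as a subset of $[0,1)^d$, and choose $g$ with $|g|=\chi_E$ and $gK_\F=\chi_E|K_\F|$. Set $G(m)=f(m)\int g(z)e(m\cdot z)\,dz$. Averaging over the shifts $v,2v,\dots,Tv$ and using the Cauchy--Schwarz inequality, we get
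\[
\Big(\int_E|K_\F|\Big)^2=\Big|\sum_mG(m)\Big|^2\lesssim\frac{\mathcal V}T\sum_{0\le j<T}\Big|\sum_mG(m+jv)\overline{G(m)}\Big|.
\]
The term $j=0$ is $\lesssim|E|$, by Parseval's identity. A term with $j\ge1$ is at most
\[
|E|^2\sup_z\Big|\sum_mf(m+jv)\overline{f(m)}e(m\cdot z)\Big|.
\]
Split $\overline{f(m)}$ along the cubes of $\F$. On each cube the weight is smooth at scale $L$. The phase has Hessian $(jH/P)(h'''(\xi_0)v_0+O(c_0))$, and its derivatives of order $k\ge3$ are $O(jHP^{-1}N^{2-k})$. After Poisson summation, $O(1+(jHL/P)^d)$ integrals have a stationary point nearby. Each is $\lesssim(jH/P)^{-d/2}$, and the others decay rapidly. So each cube contributes $\lesssim L^d[(jH/P)^{d/2}+(jHL^2/P)^{-d/2}]$. Sum over $\F$ and $j$.
\end{proof}

The following proposition is the main estimate of this section.

\begin{proposition}\label{key}
If $N\le R$, then $|S|\lesssim N/R$. If $p_d<p<\infty$ and $0<\rho\le\min(1,R/N)$, then for every measurable $E\subset\T^d$
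\begin{equation}\label{goal}
\int_E|S|\lesssim\rho|E|+R^{1-d}\rho^{1-p}.
\end{equation}
\end{proposition}

\begin{proof}
Put $Z=N^d/P=R^{d-1}a^{2-d}$, so that $S=a^{(5-d)/2}K/Z$. If $a\ge1$, then $|K|\lesssim Z$. This is trivial for $P\le1$. For $P>1$ it follows from Lemmas \ref{global} and \ref{local}, with $b=1/2$ and $L\approx P^{1/3}$. The first assertion follows.

Put $\lambda=\rho a^{(d-5)/2}$. To prove \eqref{goal} it suffices to find $\mathcal M$ with
\begin{equation}\label{mass}
\int_E|K|\lesssim\lambda Z|E|+\mathcal M/\lambda\qquad\text{and}\qquad a^3\mathcal M\le\rho^{2-p}.
\end{equation}
A term $(\mathcal MZ|E|)^{1/2}$ is allowed in the first inequality. Thus, by Parseval's identity, that inequality always holds when $\mathcal M\ge P$. If $\lambda\ge1$, then $a\ge1$ and $\mathcal M=0$ works. If $\lambda<1$ and $P\le1$, then $\mathcal M=1$ works, since $a^3\le\rho^{-6/(d-5)}\le\rho^{2-p}$. So assume $\lambda<1<P$.

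Let $\kappa>4/(d-6)$ and $b=\kappa/(2+2\kappa)$, so that $2/(d-2)<b<1/2$. Put $g=a_*^{(d-2)b-2}\le1$. Given $P^{1/3}\lesssim L\lesssim L_0$ and $\mu_0>0$, let $\F$ consist of the cubes of side $L$ with $\mu(I)>\mu_0$. Lemmas \ref{global} and \ref{local} give
\begin{equation}\label{split}
|K-K_\F|\lesssim Zg\mu_0^{1/(2+2\kappa)},\qquad\sum_{I\in\F}|I|\lesssim ZLg\mu_0^{-b}.
\end{equation}

\emph{The case $7\le d\le10$.} Take $\kappa=2p/3-1>\max(2,4/(d-6))$, so that $b>1/3$. If $P^{1/2}a_*^{1/4}>L_0$, then $a<1$ and
\[
a^3P\le a^{\frac72-\frac{4(d-1)}{d-2}}\le\rho^{-2}\le\rho^{2-p},
\]
so $\mathcal M=P$ works. Otherwise take $L\approx P^{1/2}a_*^{1/4}\ge P^{1/3}$ and $\mu_0=(\lambda/g)^{2+2\kappa}$. Then $|K-K_\F|\lesssim\lambda Z$.

The spectra of the $K_I$ lie in cubes with bounded overlap. Interpolation between $L^2$ and $L^\infty$, with smooth frequency projections as in \cite[Lemma 6.1]{TVV}, gives the first inequality below. Lemmas \ref{local} and \ref{global} give the second:
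\begin{align*}
\|K_\F\|_4^4\lesssim\Big(\sum_{I\in\F}\|K_I\|_4^{4/3}\Big)^3
&\lesssim L^{3d-5}P\left(ZL^{1-d}g\mu_0^{1/3-b}\right)^3\\
&\approx Z^3\lambda^{2-\kappa}a_*^{((d-6)\kappa-5)/2}.
\end{align*}
Since $|K_\F|\le\lambda Z+(\lambda Z)^{-3}|K_\F|^4$, we may take $\mathcal M=\lambda^{-\kappa}a_*^{((d-6)\kappa-5)/2}$. If $a\ge1$, then $a^3\mathcal M\le\rho^{-\kappa}\le\rho^{2-p}$, because $(d-5)\kappa\ge6$. If $\rho\le a<1$, then $a^3\mathcal M=\rho^{-\kappa}a^{(1-\kappa)/2}\le\rho^{2-p}$.

\emph{The case $d\ge11$.} Put $\nu=2(p+1)/(d-3)$. The assumption $p>p_d$ says that
\[
\nu>\max\left(\frac6{d-5},\ \frac{4(d-2)(d+6)}{(d-6)(d-4)(d+2)}\right),
\]
the first entry being the larger one exactly when $d\ge18$. Hence we can choose $4/(d-6)<\kappa\le\nu$ with
\begin{equation}\label{cond}
(d+2)(d-4)\nu\ge8d\kappa+4(d+2).
\end{equation}
We prove \eqref{mass} with $\mathcal M=\lambda^{-\nu}$. The second inequality holds because $a\ge\rho$ and $a^3\mathcal M=\rho^{-\nu}a^{3-(d-5)\nu/2}$. For the first we may assume $\mathcal M<P$, so that $\lambda=P^{-x}$ with $0<x<1/\nu$. Note that
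\begin{equation}\label{alow}
a_*\ge\lambda^{2/(d-3)}.
\end{equation}
Put $x_0=4/(d\nu-4)$.

a) Let $x\ge x_0$. Apply Lemma \ref{large} to the single cube $I_*$, with
\[
\mathcal V=N^d,\qquad T=P\lambda^\nu,\qquad H=\lambda^{-\nu}(\lambda/P)^{4/d}.
\]
Here $H\ge1$ because $x\ge x_0$, and $TH\le P\lambda^{4/d}\le Pa=N$ by \eqref{alow}. Also $\mathcal V/T=\mathcal MZ$. It remains to bound the bracket in the lemma by a multiple of $(\lambda/P)^2$. Its first term equals this quantity. Its second term is $\approx T^{-1}(HR)^{-d/2}$, and $R=Pa^2\ge P\lambda^{4/(d-3)}$. So it suffices that
\[
\frac d2-3+(d-2)\left(\frac\nu2-\frac6{d-3}\right)x\ge0 .
\]
This holds at $x=0$. It holds at $x=1/\nu$, since $\nu>6/(d-5)$ and $(d-2)(d-5)<(d-3)(d-4)$. Hence it holds in between.

b) Let $x<x_0$. Define $l>1/2$ by $(d-1)l=d/2+(\nu+\kappa+2)x$. Then
\begin{equation}\label{lin}
l+\kappa x\le1,\qquad(d+4)(l+\kappa x)\le d+(d\nu-4)x.
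\end{equation}
Indeed both inequalities are affine in $x$, hold at $x=0$, and reduce to \eqref{cond} at $x=x_0$. Take $L\approx P^l$. Since $\kappa>4/(d-6)>\frac{4(d-1)}{(d-2)(d-3)}$, the first inequality and \eqref{alow} give $L\lesssim P\lambda^\kappa\le L_0$. Take $\mu_0=\lambda^{2+2\kappa}$ in \eqref{split}. Then $|K-K_\F|\lesssim\lambda Z$, and Lemma \ref{large} applies to $\F$ with
\[
\mathcal V=ZL\lambda^{-\kappa},\qquad T=L\lambda^{\nu-\kappa},\qquad H=1 .
\]
Again $\mathcal V/T=\mathcal MZ$, and we need
\[
L^2(T/P)^{d/2}\lesssim\lambda^{2+2\kappa},\qquad L^2T^{-1}(P/L^2)^{d/2}\lesssim\lambda^{2+2\kappa}.
\]
The first bound is the second inequality in \eqref{lin}. The second bound is the definition of $l$.
\end{proof}

\section{Proofs of the results}

We call \emph{cap} a function $F(x,t)=\psi(x,t)\chi_{\{t\ge\Phi(x)\}}$ of the following kind. The function $\Phi$ is smooth, with positive definite Hessian, on a ball of $\R^{d-1}$. The function $\psi$ is smooth, with compact support lying over a smaller concentric ball. In particular, smooth compactly supported functions are caps. All estimates below are uniform when the radii, the supports, the bounds for the derivatives and the lower bound for the Hessian are controlled.

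For $\zeta=(\xi,s)$ we have
\[
\widehat F(\zeta)=\int e(-\xi\cdot x-s\Phi(x))\int_0^\infty\psi(x,\Phi(x)+u)e(-su)\,du\,dx,
\]
and the inner integral is a symbol of order $-1$ in $s$. By stationary phase \cite[Section 7.7]{Ho}, for $|\zeta|\gtrsim1$ and up to $O(|\zeta|^{-d-1})$, $\widehat F$ is a sum of boundedly many terms
\begin{equation}\label{stat}
g(\zeta)e(h(\zeta))\qquad\text{or}\qquad\overline{g(-\zeta)e(h(-\zeta))}.
\end{equation}
Here $g$ is a symbol of order $-(d+1)/2$ supported in a narrow cone, and the phase $h(\xi,s)=\sup_x(-\xi\cdot x-s\Phi(x))$, $s>0$, is admissible there. The same holds, with order $-(d-1)/2$, for a smooth compactly supported measure on the graph of $\Phi$. Since a cap times a coordinate is a cap,
\begin{equation}\label{decay}
|\widehat F(\zeta)|+|\nabla\widehat F(\zeta)|\lesssim(1+|\zeta|)^{-(d+1)/2}.
\end{equation}

Let $\sigma=d-2-(d-1)/p$ when $d$ and $p$ are as in Theorem \ref{main}, and let $\sigma=\frac{d(d-1)}{d+1}(1-\frac1p)$ when they are as in Theorem \ref{alld}. In both cases $\sigma>(d-1)/2$. Fix a smooth function $\phi$, equal to $1$ near the origin and supported in the open unit ball.

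\begin{lemma}\label{cap}
Let $F$ be a cap, $X\ge1$ and $0<Y\le X$. Let $U=O\operatorname{diag}(X,\dots,X,Y)$ with $O$ orthogonal, and write $\zeta=U^*m$. Put
\begin{align*}
D_F(z)&=\sum_{m\in\Z^d}F(U^{-1}(z+m))-X^{d-1}Y\int F,\\
D_F^0(z)&=X^{d-1}Y\sum_{m\ne0}\phi(\zeta/X)\widehat F(\zeta)e(m\cdot z).
\end{align*}
Then $\|D_F-D_F^0\|_p\lesssim X^\sigma$, uniformly in $X,Y,O$.
\end{lemma}

\begin{proof}
Put $G=|D_F-D_F^0|$ and let $0<\eps\le1/X$. We first mollify. Let $\widehat\varphi=\phi$. Let $\omega$ be the convolution of the Poisson kernel with a nonzero, nonnegative Schwartz function with spectrum in the unit ball. Then $\omega(z)\approx(1+|z|)^{-d-1}$, and $\widehat\omega$ is $e^{-2\pi|\zeta|}$ times a smooth function supported in the unit ball. Write $\varphi_\eps=\eps^{-d}\varphi(\cdot/\eps)$, and similarly $\omega_\eps$.

Let $\Sigma$ be the part of the graph of $\Phi$ inside the support of $\psi$. Let $\mathfrak m\ge0$ be a smooth compactly supported measure on the graph, with density $1$ near $\Sigma$. Since $F$ is Lipschitz on segments that avoid $\Sigma$,
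\[
|F-F*\varphi_\eps|\lesssim\eps\omega+\left(1+\dist(\cdot,\Sigma)/\eps\right)^{-d-1}\lesssim\eps\omega+\eps\,\mathfrak m*\omega_\eps .
\]
Periodizing and using Poisson summation, we obtain
\begin{align*}
G\lesssim\eps X^d&+X^{d-1}Y\Big|\sum_m\left(\phi(\eps\zeta)-\phi(\zeta/X)\right)\widehat F(\zeta)e(m\cdot z)\Big|\\
&+X^{d-1}Y\Big|\sum_m\eps\,\widehat\omega(\eps\zeta)\widehat{\mathfrak m}(\zeta)e(m\cdot z)\Big|.
\end{align*}
For $u\ge1$ there are $O(u^dX/Y)$ points $m$ with $|\zeta|\le uX$. So we may insert $1-\phi(\zeta/X)$ in the last sum at the cost $O(\eps X^d)$, and then replace $\widehat F$ and $\widehat{\mathfrak m}$ by their expansions at the cost $O(1)$. In both sums the coefficients now have the form \eqref{stat}, with symbols of order $-(d+1)/2$ supported in $X\lesssim|\zeta|\le1/\eps$, uniformly in $\eps$ and $X$.

Next we remove the anisotropy. Rounding the entries of $2dX(U^*)^{-1}$ gives an integer matrix $M$ such that $M_1=U^*M/X$ is within $d/2$, in norm, of $2d$ times the identity. Thus $M_1$ and $M_1^{-1}$ are bounded, and $M\Z^d$ has $\approx X/Y$ cosets in $\Z^d$. On each coset write $m=Mm'$ with $m'\in\vartheta+\Z^d$. Then
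\[
h(\zeta)+m\cdot z=Xh(M_1m')+m'\cdot M^*z,
\]
and $h\circ M_1$ is admissible. A smooth partition of unity in $m'$, with boundedly many pieces at each dyadic scale, gives
\begin{equation}\label{G}
G(z)\lesssim1+\eps X^d+X^{d-2}\sum_{\substack{N\text{ dyadic}\\1\le N\le1/(\eps X)}}\avg|S(M^*z)|.
\end{equation}
The average is over a finite family of sums \eqref{KS} with parameters $R=X$ and $N$. The map $z\mapsto M^*z$ preserves the measure of $\T^d$. So $|S(M^*z)|$ has the same distribution as $|S|$, and satisfies the same estimates.

Assume $d\ge7$ and $p>p_d$. With $\eps=X^{-2}$, Proposition \ref{key} gives $G\lesssim X^{d-2}$, which settles $p=\infty$. For finite $p$, choose $q>p_d$ and $\delta>0$ with $q(1+\delta)<p$. Take $\eps=\rho X^{-2}$ with $0<\rho\le1$. The terms with $N\le\rho X$ contribute $O(\rho)$ to the sum in \eqref{G}, and \eqref{goal} applies to the remaining $O(\log(2/\rho))$ terms. Hence
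\[
X^{2-d}\int_EG\lesssim X^{2-d}|E|+\log(2/\rho)\left(\rho|E|+X^{1-d}\rho^{1-q}\right).
\]
For $CX^{2-d}\le r\lesssim1$, take $E=\{G>rX^{d-2}\}$ and $\rho=cr^{1+\delta}$, with $C$ large and $c$ small. The terms containing $|E|$ are absorbed, and $|E|\lesssim X^{1-d}r^{-q(1+\delta)}$. Integration in $r$ gives $\|G\|_p\lesssim X^{d-2-(d-1)/p}$.

For any $d\ge2$ we have the trivial bounds
\[
X^{d-2}\|S\|_\infty\lesssim(XN)^{(d-1)/2},\qquad X^{d-2}\|S\|_2\lesssim X^{(d-1)/2}N^{-1/2}.
\]
With $\eps=X^{-2d/(d+1)}$, the first gives $G\lesssim X^{d(d-1)/(d+1)}$. With $\eps=X^{-d}$, use the first for $N\le|E|^{-1/d}$ and the second otherwise. This gives $\int_EG\lesssim X^{(d-1)/2}|E|^{(d+1)/(2d)}$, whence $|\{G>r\}|\lesssim X^dr^{-2d/(d-1)}$. Integration over $r\lesssim X^{d(d-1)/(d+1)}$ gives the second value of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{alld}]
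Consider one flat point. Since $\beta$ is nondecreasing in $\gamma$, we may denote its order by $\gamma$. In its coordinates, let $\eta$ be a smooth function with small support, equal to $1$ near the origin. Put $\eta_k(x,t)=\eta(2^kx,2^{k\gamma}t)$ and $\Phi_k(x)=2^{k\gamma}\Phi(2^{-k}x)$. Then
\begin{equation}\label{pieces}
\left(\chi_B(\eta_k-\eta_{k+1})\right)(x,t)=F_k(2^kx,2^{k\gamma}t),\qquad F_k=(\eta_0-\eta_1)\chi_{\{t\ge\Phi_k(x)\}}.
\end{equation}
The support of $\eta_0-\eta_1$ meets the graph of $\Phi_k$ only where $|x|\approx1$. There $\Phi_k$ has uniformly bounded derivatives and uniformly positive Hessian. So $F_k$ is a sum of boundedly many caps, uniformly in $k$.

For $2^k\le R$ apply Lemma \ref{cap} with $X=2^{-k}R$ and $Y=2^{-k\gamma}R$. The position of the flat point only translates the variable $z$. After dilation by $R$, what is left of $\chi_B\eta$ is bounded and has support of bounded diameter, so it contributes $O(1)$. Away from the flat points $\chi_B$ is a finite sum of caps with $X=Y=R$, and for these $D_F^0=0$. Summing the geometric series of errors, we get
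\begin{equation}\label{structure}
\|D_R-D^0\|_p\lesssim R^\sigma,
\end{equation}
where $D^0$ is the sum of suitable translates of the $D^0_{F_k}$, over all flat points and all $k$ with $2^k\le R$.

To estimate $D^0_{F_k}$, let $1\le u\le X$ and consider the integer points $m$ with $|\zeta|\le u$. They satisfy $|m|\le u/Y$ and $\dist(m,\R\Theta)\le u/X\le1$, where $\Theta$ is the normal. Since $\Theta$ is of type $\tau$, their mutual distances are $\gtrsim(X/u)^\tau$. Hence the number of nonzero ones is $\lesssim u^{1+\tau}/(YX^\tau)$, and there are none unless $u\gtrsim u_k=(YX^\tau)^{1/(1+\tau)}$. By \eqref{decay},
\[
|D^0_{F_k}|\lesssim X^{d-1-\tau}\sum_{\substack{u\text{ dyadic}\\ \max(1,u_k)\lesssim u\lesssim X}}u^{\tau-\frac{d-1}2}.
\]
If $\tau\ge(d-1)/2$, this is $\lesssim X^{(d-1)/2}\log(2R)$. Otherwise it is
\[
\lesssim X^{d-1-\tau}\max(1,u_k)^{\tau-\frac{d-1}2}.
\]
We have $u_k=1$ at the real value $k=k_*$ given by $2^{k_*}=R^{(1+\tau)/(\gamma+\tau)}$. On each side of $k_*$ the last expression is geometric in $k$, with ratio independent of $R$. It equals $R^{(d-1)/2}$ at $k=0$, equals $R^\beta$ at $k=k_*$, and decreases afterwards. In all cases
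\[
|D^0|\lesssim R^\beta+R^{(d-1)/2}\log(2R).
\]
Since $\sigma>(d-1)/2$, both theorems follow from \eqref{structure}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $p_d\le9/2$ for $d\ge8$ and $p_d\le25/8$ for $d\ge14$. Hence $1/p_d+1/(d-1)\ge3/10$ for every $d\ge7$. For $d\ge18$ this quantity equals $\frac{d^2-4d+1}{2(d-1)(d-2)}$. So either hypothesis gives $1/\gamma<1/q+1/(d-1)$ for all $q>p_d$ close enough to $p_d$. For such $q$, Theorem \ref{main} gives $\|D_R\|_q\lesssim R^{(d-1)(1-1/\gamma)}$, and H\"older's inequality covers $p\le p_d$. For $p>p_d$ apply Theorem \ref{main} directly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
1) Let $t_0=(d+1)/8$. Let $f$ be smooth and even, with $f(t)=|t|$ for $|t|\ge t_0/2$ and $f''>0$ elsewhere. The body $B=\{|x|^2/4+f(t)\le t_0\}$ is symmetric and smooth, and its Gaussian curvature is positive. Near its poles the boundary is a paraboloid. Hence its support function is $h(\xi,s)=t_0s+|\xi|^2/s$ for $|\xi|\le cs$. If $\mathcal K(\zeta)$ is the curvature at the point with normal $\zeta$, then by \cite[Corollary 7.7.15]{Ho}
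\[
\widehat\chi_B(\zeta)=\pi^{-1}\mathcal K(\zeta)^{-1/2}|\zeta|^{-\frac{d+1}2}\left(\cos\left(2\pi(h(\zeta)-t_0)\right)+O(|\zeta|^{-1})\right).
\]
Let $R$ be a large odd integer, and let $m=(m',R)$ with $m'\in\Z^{d-1}$ and $|m'|\le cR$. Then $h(Rm)-t_0=t_0(R^2-1)+|m'|^2$ is an integer, so $R^d\widehat\chi_B(Rm)\gtrsim1/R$. Test $D_R$ against $e(Rz_d)$ times a product of Fej\'er kernels of degree $\lfloor cR/d\rfloor$ in $z_1,\dots,z_{d-1}$. The pairing is $\gtrsim R^{d-2}$, and the test function has $L^{p'}$ norm $\lesssim R^{(d-1)/p}$, where $1/p+1/p'=1$.

2) We may put the flat point at the origin. By the asymptotic formula in \cite[Propositions 13 and 15]{BCGGT}, $|\widehat\chi_B(s\Theta)|\sim c|s|^{-1-(d-1)/\gamma}$ with $c>0$. Let $\xi\perp\Theta$ and let $\delta>0$ be small. Since $\gamma>2$, \eqref{pieces} and \eqref{decay} give
\begin{align*}
|\widehat\chi_B(\xi+s\Theta)-\widehat\chi_B(s\Theta)|
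&\lesssim|s|^{-\frac{d+1}2}+\sum_{k\ge0}\frac{2^{-k(d-1+\gamma)}(2^{-k}|\xi|)^\delta}{(1+2^{-k\gamma}|s|)^{(d+1)/2}}\\
&\lesssim|s|^{-\frac{d+1}2}+\left(|\xi||s|^{-1/\gamma}\right)^\delta|s|^{-1-\frac{d-1}\gamma}.
\end{align*}
Hence $|\widehat\chi_B(\xi+s\Theta)|\gtrsim|s|^{-1-(d-1)/\gamma}$ when $|s|$ is large and $|\xi||s|^{-1/\gamma}$ is small. If $\tau=0$, these conditions hold at $Rm$ for a fixed nonzero $m\in\Z^d\cap\R\Theta$ and all large $R$. If $\tau>0$, they hold at $Rm$ for large $m$ in the given set and $R=c|m|^{(\gamma+\tau)/(\tau(\gamma-1))}$, with $c$ small. In both cases
\[
\|D_R\|_p\ge R^d|\widehat\chi_B(Rm)|\gtrsim R^d(R|m|)^{-1-\frac{d-1}\gamma}\approx R^\beta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
The integer points outside a rational line stay at a positive distance from it. So, if the support of $\phi$ is small enough, the function $D^0$ in \eqref{structure} has spectrum in $\mathcal N$. On functions of mean zero, the Fourier projection $\Pi$ onto $\mathcal N$ is a finite sum of averages over subtori, hence it is bounded on $L^p$. Since $D_R-\Pi D_R=(1-\Pi)(D_R-D^0)$, the theorem follows from \eqref{structure}.
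\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} V. Bentkus, F. G\"otze, \emph{On the lattice point problem for ellipsoids}, Acta Arith. 80 (1997).
\bibitem{BCGGT} L. Brandolini, L. Colzani, B. Gariboldi, G. Gigante, G. Travaglini, \emph{Discrepancy for convex bodies with isolated flat points}, arXiv:1807.07059.
\bibitem{BCGT} L. Brandolini, L. Colzani, G. Gigante, G. Travaglini, \emph{$L^p$ and Weak-$L^p$ estimates for the number of integer points in translated domains}, Math. Proc. Cambridge Philos. Soc. 159 (2015).
\bibitem{BGHM} P. Buterus, F. G\"otze, T. Hille, G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. 227 (2022).
\bibitem{Ca} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
\bibitem{CP} F. Chamizo, C. Pastor, \emph{Lattice points in elliptic paraboloids}, Publ. Mat. 63 (2019).
\bibitem{CGG} L. Colzani, B. Gariboldi, G. Gigante, \emph{$L^p$ norms of the lattice point discrepancy}, arXiv:1805.06520.
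\bibitem{EMM} A. Eskin, G. Margulis, S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).
\bibitem{Ga} B. Gariboldi, \emph{Discrepancy of a convex set with zero curvature at one point}, arXiv:1904.02952.
\bibitem{Go} F. G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. 157 (2004).
\bibitem{Gu} J. Guo, \emph{On lattice points in large convex bodies}, Acta Arith. 151 (2012).
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem{Mo} H. L. Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, Springer, 1971.
\bibitem{Mu} W. M\"uller, \emph{Lattice points in large convex bodies}, Monatsh. Math. 128 (1999).
\bibitem{MN} W. M\"uller, W. G. Nowak, \emph{On lattice points in planar domains}, Math. J. Okayama Univ. 27 (1985).
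\bibitem{Sc} S. Schlie, \emph{On the randomized lattice-point count problem}, arXiv:2611.16769.
\bibitem{TVV} T. Tao, A. Vargas, L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998).
\end{thebibliography}
\end{document}
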